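# Perturbation theory is asymptotic for two-dimensional lattice sigma models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the low temperature expansion of the $O(N)$ model on $\mathbf Z^2$ is an asymptotic expansion in infinite volume, for the free energy and for every local rotation invariant observable. This was known for $N=2$, while for $N\ge3$ it has long been disputed. The result holds for spins in any orbit of a compact group and in any dimension $d\ge2$, so it also covers the principal chiral and $\mathbf{CP}^{N-1}$ models.

The proof is a multiscale analysis of BPHZ type, in which a Ward identity shows that the lattice action already contains the required counterterms. No cluster expansion is needed, because boxes of size polynomial in the inverse temperature determine the expansion to every order.

## 1 Introduction

The $O(N)$ model assigns a unit vector $S_x\in\mathbf R^N$ to each site of $\mathbf Z^d$, with weight $e^{-\beta H}$, where
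$$H(S)=\frac12\sum_{x\sim y}|S_x-S_y|^2 \tag{1.1}$$
and the sum runs over unoriented edges. For large $\beta$ neighbouring spins are almost parallel, which suggests expanding around a constant configuration. In two dimensions, however, no direction is selected at any positive temperature. The usual remedy is to work on a torus of side $L$ in a magnetic field $h$, to expand in $1/\beta$, and then to remove both regulators in each coefficient.

We illustrate this at first order for $d=2$. Put $m=N-1$, $g=\beta^{-1/2}$ and $S_x=(g\varphi_x,\sqrt{1-g^2|\varphi_x|^2})$. The weight becomes a Gaussian of covariance $(h-\Delta)^{-1}$ multiplied by $e^{-V}$, where
$$V=g^2\Big(\frac18\sum_{x\sim y}(|\varphi_x|^2-|\varphi_y|^2)^2-\frac12\sum_x|\varphi_x|^2+\frac h8\sum_x|\varphi_x|^4\Big)+O(g^4).$$
Let $G_0$ and $G_1$ be the values of the covariance at distances $0$ and $1$, with $L=\infty$. The Gaussian mean of the bracket, per site, is
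$$m(G_0^2-G_1^2)-\frac m2G_0+\frac h8m(m+2)G_0^2 .$$
The first two terms diverge logarithmically as $h\downarrow0$. Since $4(G_0-G_1)+hG_0=1$, the divergences cancel and the limit is $-m/16$. For neighbouring sites this leads to the prediction
$$\langle S_x\cdot S_y\rangle=1-\frac{N-1}{4\beta}-\frac{N-1}{32\beta^2}+\cdots. \tag{1.2}$$

Elitzur [Eli83] conjectured that such cancellations occur at all orders for invariant observables, and David [Dav81] established this within continuum perturbation theory. That does not show that the series describes the model. The series is obtained by sending $\beta\to\infty$ before removing the regulators, whereas a Gibbs measure is obtained in the opposite order. Patrascioiu and Seiler [PS95] argued that for $N\ge3$ the limiting coefficients depend on the boundary conditions, and questioned the validity of (1.2) and its continuation. Their conclusion was contested in [Dav95, NNW97].

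The rigorous results stop short of this question. Bricmont, Fontaine, Lebowitz, Lieb and Spencer [BFL+81] proved that the series is asymptotic for $N=2$, where the action depends only on the gradient of an angle. Giuliani and Ott [GO23] treated all $N$ when $d\ge3$, a setting in which Balaban had developed a renormalisation group [Bal95]. Kupiainen [Kup80] justified the expansion in $1/N$ at fixed temperature. To our knowledge the case $d=2$, $N\ge3$ has remained open.

The purpose of this article is to settle that case. Theorem 2.2 states that the standard series is the asymptotic expansion in every homogeneous Gibbs measure. Theorem 2.3 gives the result for general targets.

We now explain the method and the plan of the paper. Boundary conditions and a magnetic field change the free energy by $O(\beta/L+\beta h)$, and convexity reduces expectations to free energies. To obtain finitely many terms it therefore suffices to take $L$ and $1/h$ to be large powers of $\beta$. On such a torus, powers of $\log L$ are negligible against $\beta$, and an error of high order in $1/\beta$ can be summed over all sites. What we need is a bound on the Feynman diagrams of each order, in a background field, which loses only logarithms.

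For this we use the principle behind the analytic BPHZ theorem of Chandra and Hairer [CH16], which goes back to [FMRS85]: renormalisation cancellations are exploited scale by scale. A subdiagram living at a finer scale than its external legs is replaced by its Taylor remainder, which gains a power of the ratio of the two scales. What is left of its local part must then be of the size that power counting predicts at the external scale.

In [CH16] the last property is arranged by choosing counterterms. Here the action is given and nothing can be chosen. In Section 3 we derive a Ward identity which implies that the property holds nevertheless. The use of Ward identities to renormalise sigma models is classical [BZL76, MR89]. The multiscale bounds are proved in Sections 4 and 5. We organise the induction along Polchinski's equation [Pol84] rather than by a forest formula, with seminorms in the style of [CH16, BS15].

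In Section 6 we pass from formal series to partition functions by inserting a truncated solution of Polchinski's equation into Girsanov's formula. This device comes from stochastic quantisation [BG20, Duc21, GM24]. Section 7 completes the proof. As in [BFL+81, GO23], we need one a priori estimate from reflection positivity, which is proved in Appendix A.

Our results concern fixed observables as $\beta\to\infty$. They say nothing about the mass gap, about correlations at distances growing with $\beta$, or about the summability of the series.

## 2 Setting and main results

### 2.1 Spin systems

Fix $d\ge2$, a closed subgroup $\mathcal G\subset O(N)$, and a point $o\in\mathbf R^N$ whose orbit $M=\mathcal Go$ has dimension $m\ge1$. Spins take values in $M$, which carries its invariant probability measure $dS$, and the Hamiltonian is (1.1). Examples are spheres, compact matrix groups acted on from both sides, and projective spaces realised as sets of projections. We write $(\tau_xS)_y=S_{x+y}$.

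**Definition 2.1.** An infinite volume Gibbs measure for $\beta H$ is *homogeneous* if it is invariant under translations and under the reflection $x\mapsto-x$. An *invariant observable* is a smooth function of finitely many spins which is unchanged when one element of $\mathcal G$ is applied to all of them.

Every limit point of the Gibbs measures on the tori $\Lambda=(\mathbf Z/L\mathbf Z)^d$ is homogeneous. We denote the partition function on $\Lambda$ by $Z_L$, and set $f(\beta)=\lim_{L\to\infty}L^{-d}\log Z_L$.

### 2.2 The perturbative coefficients

Fix an invariant observable $F$. Averaging it with its reflection changes none of the expectations considered below, so we assume that $F$ is reflection invariant. For $h\ge0$ and $\varepsilon\in[-1,1]$, define on $M^\Lambda$
$$\mathcal E(S)=\beta H(S)+\frac{\beta h}2\sum_{x}|S_x-o|^2+\varepsilon\sum_xF(\tau_xS). \tag{2.1}$$
When $h>0$, the coefficient of $\beta$ has a unique minimum at $S\equiv o$, and this minimum is non-degenerate. For fixed $L$ and $h$, Laplace's method therefore gives an expansion in $g=\beta^{-1/2}$,
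$$L^{-d}\log\int e^{-\mathcal E}\,dS\sim m\log g+\sum_{k\ge0}f_k(L,h,\varepsilon)\,g^k. \tag{2.2}$$
Here $f_k$ vanishes for odd $k$ and is a polynomial in $\varepsilon$ of degree at most $k\vee1$. We set
$$a_k(F;L,h)=-\partial_\varepsilon f_{2k}(L,h,0),\qquad b_k(L,h)=f_{2k}(L,h,0).$$
These are the coefficients of $\beta^{-k}$ in the standard perturbation series for the expectation of $F$ and for the free energy.

### 2.3 Main results

We first state the special case discussed in the introduction.

**Theorem 2.2.** *Consider the $O(N)$ model on $\mathbf Z^2$ with $N\ge2$. For every $x\in\mathbf Z^2$, the perturbative coefficients of $S_0\cdot S_x$ have limits $a_k(x)$ as $L\to\infty$ and then $h\downarrow0$. For every $n$,*
$$\mu(S_0\cdot S_x)=\sum_{k=0}^na_k(x)\beta^{-k}+O(\beta^{-n-1})$$
*as $\beta\to\infty$, uniformly over homogeneous Gibbs measures $\mu$.*

This is contained in the following theorem, whose proof occupies the rest of the article.

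**Theorem 2.3.** *Let $d\ge2$, let $M$ be as above, and let $F$ be an invariant observable. The limits*
$$a_k(F)=\lim_{h\downarrow0}\lim_{L\to\infty}a_k(F;L,h),\qquad b_k=\lim_{h\downarrow0}\lim_{L\to\infty}b_k(L,h)$$
*exist for all $k$. For every $n$ there is a constant $C$ such that, for all $\beta\ge1$ and all homogeneous Gibbs measures $\mu$ at inverse temperature $\beta$,*
$$\Big|\mu(F)-\sum_{k=0}^na_k(F)\beta^{-k}\Big|+\Big|f(\beta)+\frac m2\log\beta-\sum_{k=0}^nb_k\beta^{-k}\Big|\le C\beta^{-n-1}.$$

**Remark 2.4.** Asymptotic expansions are unique. Hence a choice of boundary conditions which produces other limiting coefficients does not give the expansion of any homogeneous Gibbs measure.

We call $(L,h)$ *admissible* if $L^{-2}\le h\le1$ and $L$ exceeds a fixed constant depending on the support of $F$. All estimates are uniform over admissible pairs, over $\varepsilon\in[-1,1]$, and over the scale parameters. Constants may depend on $d$, $M$, $F$ and on fixed integers such as orders of expansion. We write $a\lesssim b$ for $a\le Cb$, and $a\lessapprox b$ for $a\le C(\log L)^Cb$.

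## 3 Effective potentials and a Ward identity

### 3.1 Coordinates

Identify $T_oM$ with $\mathbf R^m$ using an orthonormal basis $(e_a)$. Near $o$ we can write $S=o+\pi+\nu(\pi)$, with $\pi\in T_oM$ and with $\nu(\pi)=O(|\pi|^2)$ orthogonal to $T_oM$. Then $dS=c_MJ(\pi)\,d\pi$ with $J(0)=1$. Put $\pi_x=g\varphi_x$ and $A=h-\Delta$. In these coordinates
$$e^{-\mathcal E}dS=\big(c_Mg^me^{-\varepsilon F(o)}\big)^{L^d}\,e^{-\frac12\langle\varphi,A\varphi\rangle-V(\varphi)}\,d\varphi, \tag{3.1}$$
where $V=\sum_xv\circ\tau_x$ and
$$v(\varphi)=\frac1{4g^2}\sum_{y\sim0}|\nu(g\varphi_y)-\nu(g\varphi_0)|^2+\frac h{2g^2}|\nu(g\varphi_0)|^2-\log J(g\varphi_0)+\varepsilon\big(F(S)-F(o)\big).$$
The Taylor series of $v$ in $g$ has the form $\sum_{k\ge1}g^kv_{0,k}$. Each $v_{0,k}$ is a reflection invariant polynomial of degree at most $k+2$, depending on the values of $\varphi$ at a fixed finite set of sites.

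### 3.2 The flow

Until the end of Section 5, all objects are formal power series in $g$ whose coefficients are polynomials in $\varphi\in(\mathbf R^m)^\Lambda$. We decompose the covariance $A^{-1}$ by setting
$$P_t=e^{-tA},\qquad C_t=\int_0^tP_s\,ds=A^{-1}(1-P_t).$$
Write $\partial_x$ for the gradient with respect to $\varphi_x$, and $\partial w$ for the field $x\mapsto\partial_xw$. Set
$$Dw[\zeta]=\sum_x\zeta_x\cdot\partial_xw,\qquad \mathcal L_t=\sum_{x,y}P_t(x,y)\,\partial_x\cdot\partial_y .$$
Let $\Gamma_t$ be convolution with the centred Gaussian measure of covariance $C_t$.

Define $v_t=\sum_{k\ge1}g^kv_{t,k}$ and $V_t=\sum_xv_t\circ\tau_x$ by
$$\dot v_t=\tfrac12\mathcal L_tv_t-\tfrac12Dv_t[P_t\,\partial V_t], \tag{3.2}$$
with the initial condition above. The system is triangular: $\mathcal L_t$ lowers the degree by two, and the last term only involves lower orders in $g$. Thus $v_{t,k}$ is a well defined, reflection invariant polynomial of degree at most $k+2$.

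Summing (3.2) over translations gives Polchinski's equation for $V_t$, so that $e^{-V_t}=\Gamma_te^{-V_0}$. Comparing (2.2) with (3.1), we find
$$f_0=\log c_M-\varepsilon F(o)+\frac m{2L^d}\log\det(2\pi A^{-1}),\qquad f_k=-v_{\infty,k}(0)\quad(k\ge1). \tag{3.3}$$

### 3.3 The local part

For $c\in\mathbf R^m$, let $u_t(c)$ be the value of $v_t$ on the constant field $c$, and let $u_t'$ be the gradient of $u_t$. Naive power counting only bounds the coefficients of $u_t'$ by a constant. We need them to decay in $t$, and this is where the symmetry enters.

Choose $K_a$ in the Lie algebra of $\mathcal G$ with $K_ao=e_a$. In the coordinate $\pi$, the vector field $S\mapsto K_aS$ has the form $e_a+\xi^a(\pi)$ with $\xi^a(0)=0$. Put $\xi^a_0(\varphi)=\xi^a(g\varphi_0)$ and
$$\xi^a_t=e^{V_t}\,\Gamma_t\big(\xi^a_0e^{-V_0}\big)=\sum_{k\ge1}g^k\xi^a_{t,k}.$$
Differentiating in $t$ gives
$$\dot\xi^a_t=\tfrac12\mathcal L_t\xi^a_t-D\xi^a_t[P_t\,\partial V_t], \tag{3.4}$$
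so $\xi^a_{t,k}$ is an $\mathbf R^m$-valued polynomial of degree at most $k$.

**Lemma 3.1.** *For every $c\in\mathb f R^m$,*
$$e_a\cdot u_t'(c)=\sum_{b=1}^me_b\cdot D\xi^a_t(c)\big[P_t(0,\cdot)e_b\big]-\xi^a_t(c)\cdot\big(e^{-th}u_t'(c)+hc\big). \tag{3.5}$$

*Proof.* Apart from the magnetic term, the measure $e^{-\mathcal E}dS$ is preserved by the simultaneous action of $K_a$ on all spins. Since $K_a$ is antisymmetric, the derivative of $\frac12|S-o|^2$ along $K_a$ is $e_a\cdot S=e_a\cdot\pi$. With $\Psi_x=(e_a+\xi^a_0\circ\tau_x)e^{-V_0}$, this says that
$$\sum_x\big(\partial_x-(A\varphi)_x\big)\cdot\Psi_x+h\sum_x(e_a\cdot\varphi_x)\,e^{-V_0}=0 .$$
The identity holds for smooth functions near $g=0$, and hence for their Taylor series.

The operator $\Gamma_t$ commutes with $\partial$. Gaussian integration by parts gives $\Gamma_t(\varphi_xw)=(\varphi+C_t\partial)_x\Gamma_tw$. Applying $\Gamma_t$ and using $1-AC_t=P_t$, we obtain
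$$\sum_x(P_t\partial-A\varphi)_x\cdot\big((e_a+\xi^a_t\circ\tau_x)e^{-V_t}\big)+h\sum_xe_a\cdot(\varphi+C_t\partial)_x\,e^{-V_t}=0 .$$
Evaluate this at $\varphi\equiv c$. By translation invariance the summands do not depend on $x$, and $\partial_xV_t=u_t'(c)$. On constant fields $A$, $P_t$ and $hC_t$ act as $h$, $e^{-th}$ and $1-e^{-th}$. Dividing by $L^de^{-V_t}$ gives (3.5). ∎

## 4 Multiscale estimates

### 4.1 Seminorms

Set $\ell_t=\min\{(1+t)^{1/2},h^{-1/2}\}$ and $\omega_t=e^{-th/2}$. Then $1\le\ell_t\le L$, $h\le\ell_t^{-2}$, and
$$\int_0^\infty\omega_t\,\ell_t^{-2}\,dt\lesssim\log L. \tag{4.1}$$
Write $\langle x\rangle_\ell=1+|x|/\ell$, where $|x|$ is the distance to the origin on the torus. Let $\nabla^j$ stand for any product of $j$ forward differences. For all $j$ and $p$,
$$|\nabla^jP_t(x,y)|\lesssim\omega_t\,\ell_t^{-d-j}\,\langle x-y\rangle_{\ell_t}^{-p}. \tag{4.2}$$
This follows by periodising the usual bound for the heat kernel on $\mathbf Z^d$ at scale $(1+t)^{1/2}$. Any power of $(1+t)^{1/2}/\ell_t$ is absorbed by half of the factor $e^{-th}$.

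For a field $\psi$ define
$$\|\psi\|_{\ell,p}=\max_{j\le2}\max_x\ \ell^j\,|\nabla^j\psi_x|\,\langle x\rangle_\ell^{-p}.$$
For a polynomial $w$, let $w^{(r)}$ be its homogeneous part of degree $r$, identified with a symmetric $r$-linear form. Put $w^\circ=w-w(0)$ and
$$\|w\|_{\ell,p}=\sum_{r\ge0}\sup\big\{|w^{(r)}(\psi_1,\dots,\psi_r)|:\ \|\psi_i\|_{\ell,p}\le1\big\}.$$
The norm of a field increases with $\ell$ and decreases with $p$. The norm of a polynomial does the opposite. The inequality $\langle x+y\rangle_\ell\le\langle x\rangle_\ell\langle y\rangle_\ell$ and (4.2) give
$$\|\tau_y\psi\|_{\ell,p}\le\langle y\rangle_\ell^{p}\|\psi\|_{\ell,p},\qquad \|\nabla_z^jP_t(z,\cdot)e_b\|_{\ell_t,p}\lesssim\omega_t\,\ell_t^{-d-j}\langle z\rangle_{\ell_t}^{-p}. \tag{4.3}$$

### 4.2 Contractions at a single scale

**Lemma 4.1.** *Let $w,\tilde w$ be polynomials of degree at most $k+2$, let $\tilde W=\sum_x\tilde w\circ\tau_x$, and write $\ell=\ell_t$. For every $p\ge d$ there is $p'$, depending only on $p$, $k$ and $d$, such that:*

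*(a)* $\|(\mathcal L_tw)^{(r)}\|_{\ell,p}\lesssim\omega_t\,\ell^{-2}\,\|w^{(r+2)}\|_{\ell,p}$ *for all $r\ge0$;*

*(b)* $\|Dw[P_t\partial\tilde W]\|_{\ell,p}\lesssim\omega_t\,\|w^\circ\|_{\ell,p'}\|\tilde w^\circ\|_{\ell,p'}$;

*(c)* $\|P_t\partial\tilde W(\varphi)\|_{\ell,0}\lesssim\omega_t\,R^{k+1}\|\tilde w^\circ\|_{\ell,p'}$ *whenever $\|\varphi\|_{\ell,0}\le R$ and $R\ge1$.*

*Proof.* Since $P_t=P_{t/2}^2$, the form $(\mathcal L_tw)^{(r)}(\psi_1,\dots,\psi_r)$ equals a constant times
$$\sum_{z,b}w^{(r+2)}\big(P_{t/2}(z,\cdot)e_b,\ P_{t/2}(z,\cdot)e_b,\ \psi_1,\dots,\psi_r\big).$$
By (4.3), the first two arguments contribute $\omega_t\ell^{-2d}\sum_z\langle z\rangle_\ell^{-2p}\lesssim\omega_t\ell^{-d}$. As $d\ge2$, this proves (a).

For the other two claims, let $q\ge0$ and take fields with $\|\psi_i\|_{\ell,q}\le1$. Up to a constant factor, the $r$-linear part of $P_t\partial\tilde W$ evaluated on them is the field with components
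$$\zeta_z^b=\sum_y\tilde w^{(r+1)}\big(\tau_y\psi_1,\dots,\tau_y\psi_r,\ P_t(z-y,\cdot)e_b\big).$$
For $p'>(k+1)q+d$ and $j\le2$, (4.3) gives
$$|\nabla^j\zeta_z|\lesssim\omega_t\,\ell^{-d-j}\,\|\tilde w^\circ\|_{\ell,p'}\sum_y\langle y\rangle_\ell^{rq}\langle z-y\rangle_\ell^{-p'}\lesssim\omega_t\,\ell^{-j}\langle z\rangle_\ell^{rq}\,\|\tilde w^\circ\|_{\ell,p'}.$$
Taking $q=0$ proves (c). Taking $q=p$ and inserting $\zeta$ as one argument of $w$ proves (b). ∎

### 4.3 Taylor subtraction

Let $(\mathscr Yw)(\varphi)$ be the value of $w$ on the constant field equal to $\varphi_0$. The next lemma quantifies the gain when a renormalised subdiagram is seen from a coarser scale.

**Lemma 4.2.** *Let $w$ be a reflection invariant polynomial of bounded degree, and let $1\le\ell\le\ell'\le L$. Then*
$$\|(1-\mathscr Y)w\|_{\ell',p}\lesssim(\ell/\ell')^2\,\|w\|_{\ell,p+2}.$$

*Proof.* The function $\lambda_i(x)=\frac L{2\pi}\sin(2\pi x_i/L)$ is odd. It satisfies $|\lambda_i|\le|x|$, $|\nabla\lambda_i|\le1$, $|\nabla^2\lambda_i|\lesssim1/L$ and $\nabla_i\lambda_i(0)\gtrsim1$.

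Given $\psi$ with $\|\psi\|_{\ell',p}\le1$, write
$$\psi=\psi_0+\psi'+\psi'',\qquad\psi'=\sum_{i=1}^d\frac{\nabla_i\psi_0}{\nabla_i\lambda_i(0)}\,\lambda_i ,$$
where $\psi_0$ is regarded as a constant field. Then $\|\psi_0\|_{\ell,p+2}\le1$ and $\|\psi'\|_{\ell,p+2}\lesssim\ell/\ell'$.

The field $\psi''$ and its first differences vanish at the origin, and $|\nabla^2\psi''_x|\lesssim(\ell')^{-2}\langle x\rangle_\ell^p$. Summing twice along shortest paths gives $\|\psi''\|_{\ell,p+2}\lesssim(\ell/\ell')^2$.

Now decompose every argument of $w^{(r)}$ in this way. The term with only constant arguments is $\mathscr Yw^{(r)}$. A term with one argument of type $\psi'$ and all others constant vanishes by reflection invariance. Every remaining term carries a factor $(\ell/\ell')^2$. ∎

## 5 Summing over scales

**Proposition 5.1.** *For all $k\ge1$ and $p\ge d$, uniformly in $t\ge0$,*
$$\|v^\circ_{t,k}\|_{\ell_t,p}\lessapprox\ell_t^{-2},\qquad\|\xi^a_{t,k}\|_{\ell_t,p}\lessapprox1 .$$
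*Moreover $|f_k(L,h,\varepsilon)|\lessapprox1$.*

*Proof.* We use induction on $k$, proving the bounds for all $p$ at each stage. Assume that they hold at all orders below $k$. The initial conditions depend on finitely many sites and have bounded coefficients, so their norms at scale $\ell_0=1$ are $O(1)$.

*Step 1: the vector field.* At order $k$, the last term of (3.4) only involves $\xi^a_{s,i}$ and $v_{s,k-i}$ with $1\le i<k$. By Lemma 4.1(b), its norm at scale $\ell_s$ is $\lessapprox\omega_s\ell_s^{-2}$.

We now argue by downward induction on the degree $r$. If the part of degree $r+2$ has been bounded, then Lemma 4.1(a) gives
$$\|\dot\xi^{a,(r)}_{s,k}\|_{\ell_s,p}\lessapprox\omega_s\ell_s^{-2}.$$
For $s\le t$, the norm of a polynomial at scale $\ell_t$ is at most its norm at scale $\ell_s$. Integrating over $s$ and using (4.1) bounds the part of degree $r$. Hence $\|\xi^a_{t,k}\|_{\ell_t,p}\lessapprox1$.

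*Step 2: the local part.* Take the coefficient of $g^k$ in (3.5) and regard it as a polynomial in $c$. By Step 1 and (4.3), the first term on the right has coefficients $\lessapprox\ell_t^{-d}$. Since $\xi^a_t$ has no term of order zero in $g$, the second term only involves $u_t'$ at orders below $k$. Its coefficients are therefore $\lessapprox\ell_t^{-2}+h$. It follows that
$$\|\mathscr Yv^\circ_{t,k}\|_{\ell_t,p}\lessapprox\ell_t^{-2}. \tag{5.1}$$

*Step 3: the remainder.* We again use downward induction on the degree $r\ge1$. By (3.2), Lemma 4.1 and the two induction hypotheses,
$$\|\dot v^{(r)}_{s,k}\|_{\ell_s,p+2}\lessapprox\omega_s\ell_s^{-4}. \tag{5.2}$$
We write
$$v^{(r)}_{t,k}=\mathscr Yv^{(r)}_{t,k}+(1-\mathscr Y)v^{(r)}_{0,k}+\int_0^t(1-\mathscr Y)\dot v^{(r)}_{s,k}\,ds .$$
The first term is controlled by (5.1). Lemma 4.2 applies to the other two and gives
$$\|v^{(r)}_{t,k}\|_{\ell_t,p}\lessapprox\ell_t^{-2}+\int_0^t\frac{\ell_s^2}{\ell_t^2}\,\omega_s\ell_s^{-4}\,ds\lessapprox\ell_t^{-2}.$$
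This closes the induction.

Finally, (5.2) now also holds for $r=0$. Integrating it over $s\ge0$ and using (3.3) bounds $f_k$. ∎

**Remark 5.2.** Estimating $\mathscr Yv^\circ_{t,k}$ by integrating (5.2) would only give a constant, which would lead to a loss of powers of $L$ at each further order. The bound (5.1) says that the local parts produced at scales finer than $\ell_t$ cancel against the initial condition, up to the amount allowed by power counting. A BPHZ counterterm would have exactly this effect.

## 6 Control of the remainder

We now treat $g$ as a small positive number and set $\rho=g^{-1/4}$. For $h\ge0$, let $Z^{\rm c}(L,h,\varepsilon)$ be the integral of $e^{-\mathcal E}$ over those configurations whose spins all lie in the cap $\{o+\pi+\nu(\pi):|\pi|\le g\rho\}$.

**Proposition 6.1.** *Let $K\ge1$ and $n\ge2dK$. For all sufficiently small $g$ and all admissible $(L,h)$ with $L\le g^{-K}$,*
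$$\log Z^{\rm c}(L,h,\varepsilon)=L^d\Big(m\log g+\sum_{k=0}^nf_k(L,h,\varepsilon)g^k\Big)+O(1).$$

*Proof.* Write $U_t=\sum_{k=1}^ng^kV_{t,k}$ for the truncated effective potential, and abbreviate $|\varphi|_t=\|\varphi\|_{\ell_t,0}$.

Fix $T\ge1/h$. Let $B$ be a standard Brownian motion in $(\mathbf R^m)^\Lambda$, and set
$$Y_t=\int_t^TP_{s/2}\,dB_s,\qquad 0\le t\le T .$$
We run this process from $t=T$ down to $t=0$. Filtrations, stochastic integrals and stopping times all refer to that direction. The covariance of $Y_0$ is $C_T$. We shall prove that, uniformly in $T$,
$$I_T:=\mathbf E\big[e^{-V(Y_0)}\mathbf 1\{\|Y_0\|_\infty\le\rho\}\big]=e^{-U_T(0)+O(1)}. \tag{6.1}$$
Letting $T\to\infty$ and using (3.1) and (3.3) then gives the proposition.

*Step 1: the free process.* For $j\le2$, each component of $\nabla^jY_t(x)$ is a continuous Gaussian martingale. By (4.1) and (4.2), its variance is $\lesssim\ell_t^{-2j}\log L$. Divide $[0,T]$ into $O(\log L)$ intervals on which $\ell_t$ varies by a factor of at most two. The reflection principle and a union bound give
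$$\mathbf P\Big(\sup_t|Y_t|_t>\sqrt\rho\Big)\lesssim L^d\log L\cdot e^{-c\rho/\log L}\le\tfrac12 \tag{6.2}$$
for small $g$.

*Step 2: from the endpoint to the whole path.* Set
$$\tilde Y_t=Y_t-Q_tY_0,\qquad Q_t=(C_T-C_t)C_T^{-1}=(P_t-P_T)(1-P_T)^{-1}.$$
The process $\tilde Y$ is uncorrelated with $Y_0$, and hence independent of it.

The norm of $P_T$ on $\ell^\infty$ is at most $e^{-1}$. Together with (4.2), this gives $|Q_t\varphi|_t\le C_0\|\varphi\|_\infty$ for a constant $C_0$. By (6.2), we therefore have $\sup_t|\tilde Y_t|_t\le\rho$ with probability at least $1/2$. Define
$$\Omega=\Big\{\|Y_0\|_\infty\le\rho,\ \ \sup_t|Y_t|_t<(C_0+2)\rho\Big\}.$$
By independence,
$$\tfrac12I_T\le\mathbf E\big[e^{-V(Y_0)}\mathbf 1_\Omega\big]\le I_T . \tag{6.3}$$

*Step 3: the truncation error.* Since $V_t$ solves Polchinski's equation order by order,
$$R_t:=\dot U_t-\tfrac12\mathcal L_tU_t+\tfrac12\langle\partial U_t,P_t\partial U_t\rangle=\tfrac12\sum_{i,j\le n<i+j}g^{i+j}\langle\partial V_{t,i},P_t\partial V_{t,j}\rangle .$$
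Suppose that $|\varphi|_t\le(C_0+2)\rho$. Proposition 5.1 and Lemma 4.1(c) then give
$$|P_t\partial U_t(\varphi)|_t\lessapprox g\rho^2\,\omega_t\ell_t^{-2},\qquad|R_t(\varphi)|\lessapprox L^d(g\rho)^{n+1}\rho^2\,\omega_t\ell_t^{-4}. \tag{6.4}$$
By Taylor's theorem, we also have $|V-U_0|\lesssim L^d(g\rho)^{n+1}\rho^2$ when $\|\varphi\|_\infty\le\rho$.

Our assumption on $n$ implies $L^d(g\rho)^{n+1}\rho^2\le g^{(n+1)/4}$. On $\Omega$, both $V(Y_0)-U_0(Y_0)$ and $\int_0^T|R_t(Y_t)|\,dt$ are therefore $o(1)$.

*Step 4: change of measure.* Put $\theta_t=P_{t/2}\partial U_t(Y_t)$ until the first time that $|Y_t|_t$ reaches $(C_0+2)\rho$, and $\theta_t=0$ afterwards. This process is bounded, so
$$\mathcal D=\exp\Big(-\int_0^T\langle\theta_t,dB_t\rangle-\frac12\int_0^T\langle\theta_t,\theta_t\rangle\,dt\Big)$$
is the density of a probability measure $\mathbf Q$. On $\Omega$, Itô's formula gives
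$$e^{-U_0(Y_0)}=e^{-U_T(0)}\,\mathcal D\,\exp\int_0^TR_t(Y_t)\,dt .$$
With Step 3, this yields
$$\mathbf E\big[e^{-V(Y_0)}\mathbf 1_\Omega\big]=e^{-U_T(0)+o(1)}\,\mathbf Q(\Omega). \tag{6.5}$$

By Girsanov's theorem, $Y_t=Y_t'-\int_t^TP_{s/2}\theta_s\,ds$, where $Y'$ has under $\mathbf Q$ the law that $Y$ has under $\mathbf P$. For $s\ge t$ we have $|\cdot|_t\le|\cdot|_s$. Hence (6.4) and (4.1) show that the $|\cdot|_t$ norm of the integral is $\lessapprox g\rho^2=g^{1/2}$, which is at most $1$ for small $g$.

Consequently $\Omega$ occurs whenever $\sup_t|Y'_t|_t\le\sqrt\rho$, and (6.2) gives $\mathbf Q(\Omega)\ge1/2$. Combining this with (6.3) and (6.5) proves (6.1). ∎

## 7 Proof of the main theorem

### 7.1 Convergence of the coefficients

We begin with an elementary comparison. For $L\le L'$ and $h,h'\in[0,1]$,
$$\big|L^{-d}\log Z^{\rm c}(L,h,\varepsilon)-(L')^{-d}\log Z^{\rm c}(L',h',\varepsilon)\big|\lesssim\beta\big(L^{-1}+|h-h'|\big). \tag{7.1}$$
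To see this, cut the torus of side $LL'$ into cubes of side $L$ and close up each cube periodically. This changes the energy by $O(\beta L^{d-1})$ per cube. Do the same with cubes of side $L'$, and compare the two results. Changing $h$ to $h'$ changes the energy by $O(\beta|h-h'|)$ per site. The same argument gives
$$|L^{-d}\log Z_L-f(\beta)|\lesssim\beta/L. \tag{7.2}$$

**Lemma 7.1.** *For every $k$, the limit $f_k(\varepsilon)=\lim_{h\downarrow0}\lim_{L\to\infty}f_k(L,h,\varepsilon)$ exists and is a polynomial in $\varepsilon$. For admissible $(L,h)$,*
$$|f_k(L,h,\varepsilon)-f_k(\varepsilon)|\lesssim h^{1/4}.$$

*Proof.* Take two admissible pairs with $L\le L'\le4L$ and $|h-h'|\le1/L$, where $L$ is large. Write $\delta_j=f_j(L,h,\varepsilon)-f_j(L',h',\varepsilon)$. Put $q=2k+3$ and $g_0=L^{-1/(q+2)}$.

For every $g\in[g_0,2g_0]$, Proposition 6.1 applies to both pairs with $K=q+3$. We subtract the two expansions, use (7.1), and discard the terms of order at least $q$ by Proposition 5.1. This gives
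$$\Big|\sum_{j<q}\delta_jg^j\Big|\lessapprox g_0^q\qquad\text{for all }g\in[g_0,2g_0].$$
All norms on the polynomials of degree less than $q$ on $[1,2]$ are equivalent. Hence $|\delta_k|\lessapprox g_0^{q-k}$. Since $(q-k)/(q+2)>1/2$, we obtain
$$|\delta_k|\lesssim L^{-1/2}. \tag{7.3}$$

First take $h'=h$ and sum (7.3) over dyadic values of $L$. This shows that the limit $f_k(\infty,h,\varepsilon)$ exists and differs from $f_k(L,h,\varepsilon)$ by $O(L^{-1/2})$.

Next take $h'\in[h/4,h]$, $L=\lceil h^{-1/2}\rceil$ and $L'=\lceil(h')^{-1/2}\rceil$. This gives $|f_k(\infty,h,\varepsilon)-f_k(\infty,h',\varepsilon)|\lesssim h^{1/4}$, and a second dyadic summation proves the stated bound.

The convergence is uniform on $[-1,1]$ and the degrees in $\varepsilon$ are bounded. The limit is therefore a polynomial, and the coefficients converge. ∎

In particular the limits in Theorem 2.3 exist, with $a_k(F)=-f_{2k}'(0)$ and $b_k=f_{2k}(0)$.

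### 7.2 The asymptotic expansion

*Proof of Theorem 2.3.* We may assume that $\beta$ is large. Put $q=4n+4$ and $L=\lceil g^{-2q}\rceil$. Apply Proposition 6.1 and Lemma 7.1 with $h=L^{-2}$, and then remove the magnetic field using (7.1). This gives, uniformly in $\varepsilon\in[-1,1]$,
$$L^{-d}\log Z^{\rm c}(L,0,\varepsilon)=m\log g+\sum_{k<q}f_k(\varepsilon)g^k+O(g^q). \tag{7.4}$$

Let $\mu$ be a homogeneous Gibbs measure, and identify $\Lambda$ with the cube $\{0,\dots,L-1\}^d$. Consider the $\mathcal G$-invariant event
$$\mathcal A=\Big\{\max_{x\in\Lambda}|S_x-S_0|\le g\rho/2\Big\}.$$
Lemma A.1 and a union bound give
$$\mu(\mathcal A^c)\lesssim L^de^{-c\rho^2/\log L}\lesssim g^q. \tag{7.5}$$

Let $\Phi\ge0$ be a $\mathcal G$-invariant function on $M^\Lambda$. Under the measure $\mathbf 1_{\mathcal A}\Phi\,dS$, the marginal of $S_0$ is invariant, and hence a multiple of $dS_0$. Imposing $|S_0-o|\le g\rho/2$ therefore multiplies the total mass by a factor $\gtrsim g^m$. Under this extra constraint, all spins lie in the cap.

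By the DLR equations, the marginal of $\mu$ on $M^\Lambda$ has density at most $e^{C\beta L^{d-1}}$ with respect to the Gibbs measure on the torus. Put $\bar F=L^{-d}\sum_{x\in\Lambda}F\circ\tau_x$. This differs from its periodic version by $O(1/L)$. Combining these observations, we get
$$\mu\big(\mathbf 1_{\mathcal A}\,e^{-\varepsilon L^d\bar F}\big)\le e^{C\beta L^{d-1}}\,\frac{Z^{\rm c}(L,0,\varepsilon)}{Z_L}. \tag{7.6}$$

Taking $\varepsilon=0$ and using (7.5) yields
$$Z^{\rm c}(L,0,0)\le Z_L\le2e^{C\beta L^{d-1}}Z^{\rm c}(L,0,0).$$
Since $\beta/L\le g^q$, the expansion of $f(\beta)$ follows from (7.2) and (7.4).

For the observable, bound $Z_L$ from below by $Z^{\rm c}(L,0,0)$ in (7.6), and apply Jensen's inequality under $\mu(\,\cdot\mid\mathcal A)$. By translation invariance and (7.5), we have $\mu(\bar F\mid\mathcal A)=\mu(F)+O(g^q)$. With (7.4), this gives
$$-\varepsilon\,\mu(F)\le\sum_{k<q}\big(f_k(\varepsilon)-f_k(0)\big)g^k+O(g^q)=\varepsilon\sum_{k<q}f_k'(0)\,g^k+O(\varepsilon^2+g^q).$$
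We use this with $\varepsilon=g^{q/2}$ and with $\varepsilon=-g^{q/2}$, and conclude that
$$\mu(F)=-\sum_{k<q}f_k'(0)\,g^k+O(g^{2n+2}).$$
The odd coefficients vanish and $g^2=1/\beta$, so this is the required expansion. None of the constants depends on $\mu$. ∎

## Appendix A. Alignment of spins

We use Gaussian domination, due to Fröhlich, Simon and Spencer [FSS76]. On a torus of even side, for any compactly supported single spin measure on $\mathbf R^N$, the Gibbs measure of $\beta H$ satisfies
$$\Big\langle\exp\sum_e\eta_e\cdot\nabla_eS\Big\rangle\le\exp\Big(\frac1{2\beta}\sum_e|\eta_e|^2\Big) \tag{A.1}$$
for every $\mathbf R^N$-valued function $\eta$ on the edges, each edge being given one orientation. The inequality is usually stated for gradients $\eta$, and the general case follows by orthogonal projection.

The next lemma transfers this bound to all translation invariant Gibbs measures. The argument is in the spirit of [BK06].

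**Lemma A.1.** *There is $c>0$ such that the following holds. Let $\mu$ be a translation invariant Gibbs measure, let $L\ge2$, and let $x\in\Lambda=\{0,\dots,L-1\}^d$. For every unit vector $w\in\mathbf R^N$ and every $r>0$,*
$$\mu\big(w\cdot(S_x-S_0)>r\big)\le2\exp\big(-c\beta r^2/\log L\big).$$

*Proof.* In dimension $d\ge2$, the effective resistance between two points of $\Lambda$, within $\Lambda$, is $O(\log L)$. Hence there is a flow $\iota$ on the edges of $\Lambda$ with $\sum_e\iota_e\nabla_eS=S_x-S_0$ and $\sum_e\iota_e^2\lesssim\log L$.

Tile a cube of side $2jL$ by $(2j)^d$ translates of $\Lambda$. Let $\chi_i$ be the indicator of the corresponding translate of the event in question. Given a set $\mathcal I$ of tiles, apply (A.1) on the torus of side $2jL$, taking for $\eta$ a multiple of the sum of the translates of $\iota w$ over $\mathcal I$. Markov's inequality, optimised over the multiple, gives
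$$\Big\langle\prod_{i\in\mathcal I}\chi_i\Big\rangle\le\kappa^{|\mathcal I|},\qquad\kappa=\exp(-c\beta r^2/\log L).$$
Since $e^{\chi_i}\le1+2\chi_i$, it follows that $\langle e^{\sum_i\chi_i}\rangle\le\exp(2\kappa(2j)^d)$.

By Jensen's inequality and the DLR equations,
$$(2j)^d\,\mu(\chi_1)\le\log\mu\big(e^{\sum_i\chi_i}\big)\le C\beta(jL)^{d-1}+2\kappa(2j)^d .$$
Divide by $(2j)^d$ and let $j\to\infty$. ∎

## Appendix B. Index of notation

| Symbol | Meaning | Section |
|---|---|---|
| $M$, $m$, $o$ | Target space, its dimension, its base point | 2.1 |
| $g$, $h$, $\varepsilon$ | $\beta^{-1/2}$, magnetic field, source for $F$ | 2.2 |
| $f_k$ | Perturbative coefficients of the free energy | 2.2 |
| $\lessapprox$ | Inequality up to a constant and a power of $\log L$ | 2.3 |
| $P_t$, $C_t$ | Covariance at scale $t$, and up to scale $t$ | 3.2 |
| $v_t$, $V_t$ | Effective density and effective potential | 3.2 |
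| $u_t$, $\xi^a_t$ | Local part of $v_t$, nonlinear part of the effective symmetry | 3.3 |
| $\ell_t$, $\omega_t$ | Length scale and mass damping at time $t$ | 4.1 |
| $\mathscr Y$ | Taylor operator | 4.3 |
| $\rho$, $Z^{\rm c}$ | Field cutoff $g^{-1/4}$, partition function on the cap | 6 |
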